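# Collisions of smooth rigid bodies in a three-dimensional viscous fluid require jamming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finitely many rigid bodies of arbitrary smooth shape in a three-dimensional incompressible Navier–Stokes fluid with no-slip conditions. We prove that, for every finite-energy weak solution, a first collision can only occur in a jammed configuration, that is, one which carries internal forces in static equilibrium without any load. In particular, collisions never occur for any number of convex bodies in the whole space or above a plane, for one body of any shape above a plane, or for generic shapes in any smooth container. This extends the results of Hillairet and Takahashi [HT1] for one ball above a plane, and of Hillairet and Sabbagh [HS] for balls in a Stokes fluid.

## 1 Introduction

Two solids which approach each other in a viscous fluid must expel the film between them. For spheres at distance $d$, the resulting *lubrication* force is proportional to $\dot d/d$. It is just singular enough to prevent contact, and many models of dense suspensions rely on this property. Whether the full fluid–solid equations share it is a basic question in their Cauchy theory: weak solutions exist globally [F], but the equations contain no law for a collision.

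In two dimensions, collisions were excluded for a disc near a wall by Hesla [He] and Hillairet [H]. Several discs were studied by Sabbagh [Sa], and a rotating ellipse in a channel by Bonheure, Hillairet, Patriarca and Sperone [BHPS]. Gérard-Varet and Hillairet [GH] found the boundary regularity needed in a symmetric fall. They suggested that, grazing collisions aside, their result might persist for general geometries and weak solutions.

However, dimension three is the critical one, and there the answer depends on the geometry. A ball does not reach a plane wall [HT1], and finitely many balls in $\mathbb R^3$ do not collide if the fluid obeys the Stokes equations [HS]. On the other hand, a ball falling between two obstacles whose distance equals its diameter can touch them in finite time [HT2]. These results concern gaps described by a single distance. We know of no criterion for general shapes. For such shapes the gap deforms as the bodies turn, contacts may be degenerate or fill a curve, and pockets of fluid may be sealed off.

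We make two contributions. First, we show that a first collision requires a jammed configuration, whatever the number and the shapes of the bodies. Second, we deduce that collisions are impossible in several classical settings and for generic shapes. We use no symmetry, smallness or energy inequality.

Our starting point is the argument of Lefebvre-Lepot, Mehmood, Perrin and Zatorska [LMPZ, Proposition 4.5] for a chain of lubricated inertial spheres. They sum the balance of forces over a block of particles and integrate in time. Since $\dot d/d$ is an exact derivative, the momentum then controls the logarithms of the gaps. The argument closes because a chain with positive free length cannot shut all its gaps at once. Here, the translation of a block is replaced by a virtual rigid motion which opens every contact, and positive free length by the absence of jamming. The logarithm is replaced by

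$$
E=\sum_{\text{pairs}}\int \frac{w}{\Delta g}\,\frac{dx}{g},
$$

where $g$ is the thickness of the gap and $w$ is the virtual opening velocity.

The unweighted integral of $1/g$ is the thin-film entropy of Bernis and Friedman [BF], used for a fluid under a beam by Grandmont and Hillairet [GrH]. The weight $w/\Delta g$ makes it compatible with rigid motions. This requires $\Delta g>0$ at the contacts, which we obtain from the dissipation alone, in the spirit of Starovoitov [St]. The cubic profile of our test field is that of [H].

Section 2 presents the model and Section 3 the results. Section 4 analyses the gaps, and Section 5 establishes the integrated balance of forces. The applications are proved in Section 6. Appendix A justifies our class of test fields.

## 2 The fluid–solid dynamics

### 2.1 Description of the bodies

Let $\Omega\subset\mathbb R^3$ be a connected open set, bounded or not, with a $C^\infty$ boundary which may be empty. We regard $S_0=\mathbb R^3\setminus\Omega$ as a fixed body. The moving bodies $S_1,\dots,S_N$ are closures of bounded $C^\infty$ domains with connected complements. At time $t$ they occupy $S_i(t)=X_i(t)S_i$, where $X_i(t)$ is a rigid displacement. The sets $S_0,S_1(t),\dots,S_N(t)$ have disjoint interiors, and at $t=0$ they are disjoint.

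We denote by $n_i$ the outer normal of $S_i(t)$ and by $F(t)=\Omega\setminus\bigcup_iS_i(t)$ the fluid region. The viscosity is $\nu>0$. The density $\rho$ equals a constant $\rho_F\ge0$ in the fluid. In each moving body it is bounded, positive and carried by the motion. The case $\rho_F>0$ is the Navier–Stokes system, and $\rho_F=0$ is the Stokes–Newton system.

### 2.2 The weak formulation

**Definition 2.1.** Let $f\in L^1(0,T_*;L^2_{loc})$. A *weak solution* on $[0,T_*]$ consists of Lipschitz paths $X_i$ and a divergence-free field $u$ on $\mathbb R^3$ such that:

- $u\in L^2(0,T_*;H^1_{loc}(\mathbb R^3))$ and $\sqrt\rho\,u\in L^\infty(0,T_*;L^2_{loc}(\mathbb R^3))$;
- $u=0$ on $S_0$, and $u$ is the rigid velocity of $X_i$ on $S_i(t)$;
- the identity
$$
\int_0^{T_*}\!\!\int \rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\nu\nabla u:\nabla\varphi+\rho f\cdot\varphi=0 \tag{2.1}
$$
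holds for every divergence-free $\varphi\in C_c^\infty((0,T_*)\times\Omega)$ which is rigid in a neighbourhood of each body.

This class contains the usual finite-energy weak solutions, in particular those of [F].

## 3 The main no-collision result

### 3.1 Jammed configurations

Consider the bodies at a fixed time. Let $\mathcal C$ be the union of the contact sets $C_{ij}=S_i\cap S_j$, $j<i$. These sets are compact. They are pairwise disjoint, since three smooth bodies with disjoint interiors cannot share a point.

Let $\mathcal R$ be the space of families $\xi=(\xi_1,\dots,\xi_N)$ of rigid velocity fields, and put $\xi_0=0$. The opening velocity at $c\in C_{ij}$ is

$$
\ell_c(\xi)=(\xi_i-\xi_j)(c)\cdot n_j(c).
$$

**Definition 3.1.** The configuration is *jammed* if there are finitely many points $c_l\in\mathcal C$, numbers $\lambda_l\ge0$ and a bounded, locally constant function $p$ on $F$ such that

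$$
\sum_l\lambda_l\,\ell_{c_l}(\xi)+\sum_{i=1}^N\int_{\partial S_i\setminus\mathcal C}p\,\xi_i\cdot n_i=0\qquad\text{for all }\xi\in\mathcal R, \tag{3.1}
$$

and either some $\lambda_l$ is positive or $p$ is not constant.

Thus compressive normal contact forces and hydrostatic pressures exert no net force or torque on any moving body. If $F$ is connected and $\mathcal C$ has zero area, the pressure term vanishes. We then recover the balanced stresses familiar from hard-sphere packings; see [BBK].

### 3.2 The main theorem

**Theorem 3.2.** *Suppose that a weak solution has a first contact at time $T\in(0,T_*]$.*

1. *At each contact point, the second fundamental forms of the two surfaces, taken with respect to the same normal, are different. The contact set lies in finitely many smooth compact arcs, and $F(T)$ has finitely many components.*
2. *The configuration at time $T$ is jammed.*

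To state the generic result, write $S_i=\{h_i\le0\}$ with $h_i$ smooth and $\nabla h_i\neq0$ on $\{h_i=0\}$. Fix a ball $B_0$ containing all the reference shapes in its interior. For small polynomials $P=(P_1,\dots,P_N)$ of degree at most $13$, set $S_i^P=\{x\in B_0:h_i+P_i\le0\}$.

**Corollary 3.3.** *In each of the following cases, no weak solution has a contact in finite time, whatever its initial velocity and the force $f$.*

1. *All the bodies are convex, and $S_0$ is convex or empty.*
2. *$\Omega$ is a half-space, and there is one body, of arbitrary shape.*
3. *$\Omega$ is arbitrary and the bodies are the $S_i^P$, with $P$ outside a Lebesgue-null set which depends only on $\Omega$ and the $h_i$.*

**Remark 3.4.** The exception in Theorem 3.2 cannot be removed. In the collision of [HT2], the ball has two antipodal contacts, and equal forces at these points satisfy (3.1). We do not claim that every jammed configuration can be reached.

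**Remark 3.5 (Notation).** We work on $[t_0,T]$, and move $t_0$ closer to $T$ finitely many times. The constants in $\lesssim$ and $O(\cdot)$ may depend on the solution, but not on $t$. We fix a ball $B$ containing all the constructions below and set
$$\sigma(t)=1+\|u(t)\|_{H^1(B)}\in L^2(t_0,T).$$
A function of $(t,x)$ is called *regular* if it is smooth in $x$ and, together with each of its $x$-derivatives, is bounded and uniformly Lipschitz in $t\in[t_0,T]$.

Part 1 of the theorem is proved in Section 4, and part 2 in Section 5.

## 4 Analysis of the gaps

### 4.1 Coordinates and conservation of mass

Fix $j<i$ with $C_{ij}\neq\emptyset$ at time $T$. We use the frame which moves with $S_j$ and coincides with the fixed frame at time $T$.

A point near $C_{ij}$ can be written $x+d\,n_j(x)$ with $x\in\partial S_j$. The volume element is $J(x,d)\,dx\,dd$, where $dx$ is the area element and $J(x,0)=1$. We replace $d$ by $y=\int_0^dJ(x,d')\,dd'$, so that the volume element becomes $dx\,dy$. A vector field has components $(v',v_3)$ in these coordinates, with $v'$ tangent to $\partial S_j$ at $x$. Its divergence is $\operatorname{div}v'+\partial_yv_3$. For functions of $x$ and for tangent fields, $\nabla$, $\operatorname{div}$ and $\Delta$ denote the operators of $\partial S_j$.

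The two boundaries are tangent along $C_{ij}$. By the implicit function theorem and compactness, there are a bounded neighbourhood $M$ of $C_{ij}$ in $\partial S_j$ and $y_0>0$ such that, in $U=\overline M\times[-y_0,y_0]$,

$$
S_j=\{y\le0\},\qquad S_i(t)=\{y\ge g(t,x)\},
$$

with $g$ regular and $g<y_0/2$. We have $g>0$ for $t<T$, and $g(T)$ vanishes exactly on $C_{ij}$. We arrange that no other body meets $U$ and that the sets $U$ of different pairs are disjoint. Since $g\ge0$ has bounded second derivatives, after shrinking $M$ we have

$$
|\nabla g|\lesssim g^{1/2}. \tag{4.1}
$$

We call $G=\{x\in M,\ 0<y<g\}$ the gap.

Let $v$ be the velocity in the moving frame. It vanishes on $S_j$, it is rigid with bounded coefficients on $S_i$, and $\|v\|_{H^1(U)}\lesssim\sigma$. Set

$$
\gamma=\Big(\int_0^g|\nabla v|^2dy\Big)^{1/2},\qquad Q=\int_0^gv'\,dy,\qquad V=v'|_{y=g}.
$$

**Lemma 4.1.** *For almost every $t$, the field $V$ is uniformly bounded in $C^1(M)$, and*

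$$
\|\gamma\|_{L^2(M)}\lesssim\sigma,\qquad |Q|\lesssim g^{3/2}\gamma,\qquad \|v/g\|_{L^2(G)}\lesssim\sigma, \tag{4.2}
$$

$$
\partial_tg+\operatorname{div}Q=0. \tag{4.3}
$$

*Proof.* The field $V$ comes from the trace of a bounded rigid field on a regular graph. Integration from $y=0$ gives $|v|\lesssim g^{1/2}\gamma$ in $G$, which yields (4.2). By incompressibility, $\operatorname{div}Q=V\cdot\nabla g-v_3|_{y=g}$. This equals $-\partial_tg$ because the graph moves with $v$. ∎

### 4.2 Exclusion of osculating contacts

At a contact point, the Hessian of $g(T)$ is non-negative. Up to sign, it is the difference of the two second fundamental forms.

**Proposition 4.2.** *For every $c\in C_{ij}$ we have $\nabla^2g(T,c)\neq0$, and hence $\Delta g(T,c)>0$.*

*Proof.* Take an area-preserving chart centred at $c$, and suppose that the Hessian vanishes. Since $g(T)\ge0$, its third derivatives vanish at $c$ as well. Thus $g(T,x)\lesssim|x|^4$.

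Let $\eta\ge0$ be a cut-off supported in the unit disc and equal to $1$ for $|x|\le1/2$. For small $\delta$, put

$$
Y_\delta(t)=1+\delta^{-6}\int\eta(x/\delta)\,g(t,x)\,dx .
$$

Then $Y_\delta(T)\le C_0$ with $C_0$ independent of $\delta$.

On $\{|x|\le\delta\}$, the function $g(t)$ differs from its cubic Taylor polynomial by $O(\delta^4)$. All norms on cubic polynomials are equivalent, and $g\ge0$. After rescaling, this gives

$$
\sup_{|x|\le\delta}g(t,x)\lesssim\delta^4Y_\delta(t). \tag{4.4}
$$

By (4.2), (4.3) and the Cauchy–Schwarz inequality,

$$
|\dot Y_\delta|\lesssim\delta^{-7}\int_{|x|\le\delta}g^{3/2}\gamma\,dx\lesssim\delta^{-7}\,(\delta^4Y_\delta)^{3/2}\,\delta\,\sigma=Y_\delta^{3/2}\sigma .
$$

Hence $|\frac{d}{dt}Y_\delta^{-1/2}|\le C_1\sigma$, uniformly in $\delta$. Choose $t_1<T$ with $C_1\int_{t_1}^T\sigma\le\frac12C_0^{-1/2}$. Then $Y_\delta(t_1)\le4C_0$ for all small $\delta$. Letting $\delta\to0$ in (4.4) gives $g(t_1,c)=0$, which contradicts the definition of $T$. ∎

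We shrink $M$ so that $\Delta g$ is bounded below by a positive constant on $[t_0,T]\times M$.

Each contact point is the centre of an area-preserving chart in which $\partial_1^2g>0$. By the implicit function theorem, we can therefore cover $C_{ij}$ by finitely many coordinate rectangles $R_\alpha=(-a,a)\times(-b,b)\Subset M$, with $a,b$ depending on $\alpha$, which have the following property:

$$
\begin{gathered}
x_1\mapsto g(t,x_1,x_2)\text{ is uniformly convex,}\\
\text{and its minimum point }x_1^*(t,x_2)\in(-a/4,a/4)\text{ is regular.}
\end{gathered} \tag{4.5}
$$

*Proof of Theorem 3.2, part 1.* In $R_\alpha$, the contact set lies on the arc $x_1=x_1^*(T,x_2)$. The gap over each side of this arc is connected. Hence each contact point has a neighbourhood meeting at most two components of $F(T)$. Any other point of $\partial S_i(T)$ has a neighbourhood meeting only one.

Since $\Omega$ is connected, every component has a boundary point in the compact set $\bigcup_{i\ge1}\partial S_i(T)$. There are thus finitely many components. ∎

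### 4.3 An approximate Reynolds flux

In lubrication theory, a pressure $m/g^2$ drives a flux proportional to $m\nabla g+O(g)$. The next lemma shows that fluxes of this form can accommodate any opening velocity.

**Lemma 4.3.** *There is a neighbourhood $M'\Subset M$ of $C_{ij}$ with the following property. For every regular $w$, there is a regular tangent field $q$, depending linearly on $w$ at each time, such that*

$$
\operatorname{div}q=w\ \text{ on }M',\qquad q=m\nabla g+O(g),\qquad m:=\frac{w}{\Delta g}.
$$

*Proof.* We have $\operatorname{div}(m\nabla g-g\nabla m)=w-g\Delta m$, so it remains to remove the last term.

Let $\theta_\alpha\in C_c^\infty(R_\alpha)$ have sum $1$ near $C_{ij}$. Let $\kappa_\alpha\in C_c^\infty(-a,a)$ equal $1$ on $[-a/2,a/2]$. Define

$$
r_\alpha=\kappa_\alpha(x_1)\Big(\int_{x_1^*(t,x_2)}^{x_1}(\theta_\alpha\,g\,\Delta m)(t,z,x_2)\,dz\Big)\,\partial_1 .
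$$

This field is regular and compactly supported in $R_\alpha$. By (4.5), $g$ increases along the path of integration, so $|r_\alpha|\lesssim g$.

The difference $\operatorname{div}r_\alpha-\theta_\alpha g\Delta m$ is supported in a fixed compact subset of $R_\alpha\cap\{|x_1|\ge a/2\}$. This set does not meet $C_{ij}$. Therefore $q=m\nabla g-g\nabla m+\sum_\alpha r_\alpha$ has the required properties. ∎

## 5 Toward the integrated balance of forces

Throughout this section we assume that the configuration at time $T$ is **not** jammed, and we derive a contradiction.

### 5.1 Obtaining a test field

Let $F_1,\dots,F_L$ be the components of $F(T)$, and set

$$
A_k(\xi)=\sum_{i=1}^N\int_{\partial F_k\cap\partial S_i(T)}\xi_i\cdot n_i .
$$

The contact set has zero area, so $A=(A_k)$ maps $\mathcal R$ into $H=\{a\in\mathbb R^L:\sum a_k=0\}$.

**Lemma 5.1.** *The map $A:\mathcal R\to H$ is onto. There is $\bar\xi\in\ker A$ with $\ell_c(\bar\xi)>0$ for every $c\in\mathcal C$.*

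*Proof.* If $A$ were not onto, some non-constant $(p_k)$ would satisfy $\sum p_kA_k=0$. This is (3.1) with $\lambda=0$.

The restrictions of the $\ell_c$ to $\ker A$ form a compact set. If no $\bar\xi$ existed, the separation theorem would place $0$ in its convex hull. A finite convex combination $\sum\lambda_l\ell_{c_l}$ would then vanish on $\ker A$, and hence be a linear combination of the $A_k$. This is again (3.1). ∎

We now extend this opening motion to the fluid. Below, $a\otimes n$ denotes the linear map $z\mapsto(z\cdot n)a$.

**Proposition 5.2.** *There are a Lipschitz path $\xi(t)\in\mathcal R$ and, for $t\in[t_0,T)$, a divergence-free field $\varphi=\tilde\varphi-\varphi^c$ supported in $B$ and equal to $\xi_i(t)$ on $S_i(t)$ for $0\le i\le N$, such that:*

1. *$\varphi^c$ is bounded in $H^1$, and $\partial_t\varphi^c$ is bounded in $L^2$, uniformly in time.*
2. *$\tilde\varphi$ is locally Lipschitz on $[t_0,T)\times\mathbb R^3$. Outside the gaps, it is uniformly bounded together with its first derivatives.*
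3. *In each gap,*
$$
|\tilde\varphi|\lesssim g^{-1/2},\qquad|\partial_t\tilde\varphi|+|\nabla\tilde\varphi|\lesssim g^{-3/2}, \tag{5.1}
$$
*and, in the frame of $S_j$,*
$$
\nabla\tilde\varphi=-\frac{\mu}{g^2}\Big(6-\frac{12y}{g}\Big)\nabla g\otimes n_j+O(g^{-1}). \tag{5.2}
$$
*Here $\mu(t,x)\ge0$ is regular, is supported in a fixed compact subset of $M$, and is bounded below by a positive constant near $C_{ij}$.*

*Proof.* In Steps 1–3, $\xi(t)$ is an arbitrary Lipschitz path. At each time the construction is linear in $\xi(t)$. The path is chosen in Step 4.

*Step 1: the field near a contact.* Let $(b',b_3)$ be the components of $\xi_i-\xi_j$ in the frame of $S_j$. Set

$$
\beta=b'|_{y=g},\qquad w=b_3|_{y=g}-\beta\cdot\nabla g .
$$

These functions are regular, and $w(T,c)=\ell_c(\xi(T))$ for $c\in C_{ij}$. Let $q$ and $m$ be given by Lemma 4.3. For $x\in M'$ and $s=y/g$, define

$$
\Psi=\begin{cases}0,&y\le0,\\[2pt]-(3s^2-2s^3)\,q+(s^3-s^2)\,g\beta,&0<y<g,\\[2pt]-q+\displaystyle\int_g^yb'\,dy',&y\ge g,\end{cases}
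\qquad\varphi^{ij}=(\partial_y\Psi,\,-\operatorname{div}\Psi).
$$

Both $\Psi$ and $\partial_y\Psi$ are continuous across the two interfaces. Thus $\varphi^{ij}$ is locally Lipschitz and divergence-free where $g>0$. It vanishes on $S_j$. On $S_i$, the identities $\operatorname{div}b'=-\partial_yb_3$ and $\operatorname{div}q=w$ give $-\operatorname{div}\Psi=b_3$, so that $\varphi^{ij}=\xi_i-\xi_j$.

By (4.1), $|q|+|g\beta|\lesssim g^{1/2}$. Since $q$, $\beta$ and $g$ are regular, the chain rule and (4.1) give, in the gap,

$$
|\nabla_x^k\partial_y^l\partial_t^r\Psi|\lesssim g^{\frac12-\frac k2-l-r}\qquad(k+l+r\le2,\ r\le1).
$$

Hence $\varphi^{ij}$ satisfies (5.1). Returning to the fixed frame only adds $O(|\varphi^{ij}|+|\nabla\varphi^{ij}|)$ to the time derivative.

All spatial derivatives of the components of $\varphi^{ij}$ are $O(g^{-1})$, except

$$
\partial_y^2\Psi=-g^{-2}(6-12s)\,m\nabla g+O(g^{-1}).
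$$

The differential of the coordinate map differs from its value at $y=0$ by $O(g)$. Therefore $\varphi^{ij}$ satisfies (5.2) with $m$ in place of $\mu$.

*Step 2: gluing.* Let $\theta_{ij}$ be a cut-off attached to $S_j$, supported in $M'\times(-y_0,y_0)$ and equal to $1$ near $C_{ij}$. Put $\theta_*=1-\sum\theta_{ij}$. On the support of $\theta_*$ the bodies stay uniformly apart. We can thus choose fixed $\chi_i\in C_c^\infty(\mathbb R^3)$ which, on this support, equal $1$ on $S_i(t)$ and $0$ on the other bodies. Set

$$
\tilde\varphi=\sum_{\text{pairs}}\theta_{ij}\,(\xi_j+\varphi^{ij})+\theta_*\sum_{i=1}^N\chi_i\xi_i .
$$

This field equals $\xi_i$ on $S_i(t)$ and satisfies property 2 and (5.1). In particular, it is bounded in $L^2$, up to and including $t=T$.

Its divergence $e$ is Lipschitz on $[t_0,T]\times\mathbb R^3$, vanishes on the bodies and has integral zero. It is supported in a fixed compact set $K$ disjoint from $\mathcal C$.

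*Step 3: correction of the divergence.* We use Bogovskii's theorem [Ga, Section III.3]: on a bounded Lipschitz domain $O$, the divergence has a bounded linear right inverse from mean-zero $L^2(O)$ to $H_0^1(O)^3$.

Cover $K\cap\overline{F(T)}$ by finitely many small open balls. We choose them so that the closure of each meets at most one body at time $T$, and so that its fluid part $O_l$ is a Lipschitz domain. Let $O_l(t)\subset F(t)$ move with that body, or stay fixed if there is none. A fixed partition of unity, compactly supported in the balls, splits $e=\sum e_l$ with $e_l$ supported in $\overline{O_l(t)}$ for $t$ close to $T$.

Let $a_l(t)=\int e_l$, and fix $\eta_l\in C_c^\infty(O_l)$ of integral $1$. In the frame of $O_l(t)$, the function $e_l-a_l\eta_l$ is Lipschitz in time with values in mean-zero $L^2$. It is therefore the divergence of a field in $H_0^1(O_l(t))$ which satisfies the bounds of property 1.

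It remains to treat $\sum a_l\eta_l$. Define

$$
\Lambda_k(t)\,\xi(t)=\sum_{O_l\subset F_k}a_l(t).
$$

This gives linear maps $\Lambda(t):\mathcal R\to H$ which are Lipschitz in $t$. If $O_l$ and $O_{l'}$ lie in the same component $F_k$, then $\eta_l-\eta_{l'}$ is the divergence of a fixed field in $C_c^\infty(F_k)$. Its support lies in $F(t)$ for $t$ close to $T$. Consequently, if

$$
\Lambda(t)\xi(t)=0, \tag{5.3}
$$

we obtain a field $\varphi^c$ which vanishes on the bodies, has divergence $e$ and satisfies property 1.

*Step 4: choice of $\xi(t)$.* We claim that $\Lambda(T)=-A$. Indeed, $\Lambda_k(T)\xi=\int_{F_k}\operatorname{div}\tilde\varphi(T)$. Apply the divergence theorem after multiplying $\tilde\varphi(T)$ by a cut-off which vanishes within distance $\varepsilon$ of $\mathcal C$ and equals $1$ beyond distance $2\varepsilon$. Since $\mathcal C$ lies in finitely many arcs, the fluid within distance $2\varepsilon$ of $\mathcal C$ has volume $O(\varepsilon^3)$. The gradient of the cut-off is thus $O(\varepsilon^{1/2})$ in $L^2(F_k)$. As $\tilde\varphi(T)\in L^2$, the claim follows by letting $\varepsilon\to0$.

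By Lemma 5.1, $\Lambda(t)$ is onto for $t$ close to $T$. Let $\xi(t)$ be the orthogonal projection of $\bar\xi$ onto $\ker\Lambda(t)$. This path is Lipschitz, satisfies (5.3), and has $\xi(T)=\bar\xi$.

For this choice, $m=w/\Delta g$ is bounded below by a positive constant on a neighbourhood of $C_{ij}$. Let $\zeta(x)\in[0,1]$ be a cut-off supported in that neighbourhood and equal to $1$ near $C_{ij}$, and set $\mu=\zeta m$. On the part of the gap where $\zeta\neq1$ or $\theta_{ij}\neq1$, the thickness $g$ is bounded below. Hence (5.2) follows from Step 1. ∎

### 5.2 Uniform bounds on the forces

Define

$$
E(t)=\sum_{\text{pairs}}\int_M\frac{\mu}{g}\,dx .
$$

This function is non-negative and locally Lipschitz on $[t_0,T)$. For each pair, $\int_Mg^{-1}dx\lesssim1+E$.

The next proposition is the counterpart of the identity $\dot d/d=\frac{d}{dt}\log d$ used in [LMPZ].

**Proposition 5.3 (Viscous force).** *For almost every $t$,*

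$$
\int\nabla u:\nabla\varphi=-6\,\frac{dE}{dt}+O(E+\sigma^2).
$$

*Proof.* The field $\varphi^c$ and the region outside the gaps contribute $O(\sigma)$.

In a gap we pass to the frame of $S_j$, where $\nabla u$ and $\nabla v$ differ by a bounded matrix. By (5.1), replacing one by the other costs $O(\int_Mg^{-1/2}dx)=O(1+E)$. The remainder in (5.2) contributes at most

$$
C\sigma\|g^{-1}\|_{L^2(G)}\lesssim\sigma(1+E)^{1/2}.
$$

The tangential part of $(n_j\cdot\nabla)v$ is $\partial_yv'+O(g|\nabla v|+|v|)$. Against the main term of (5.2), which is $O(g^{-3/2})$, this error contributes $O(\sigma)$ by (4.2). We are left with

$$
I=-\int_M\frac{\mu\nabla g}{g^2}\cdot\int_0^g\Big(6-\frac{12y}{g}\Big)\partial_yv'\,dy\,dx .
$$

The inner integral equals $-6V+12Q/g$. Integrating by parts on $M$ and using (4.3), we find

$$
\begin{aligned}
I&=-6\int_M\mu V\cdot\nabla(g^{-1})+6\int_M\mu Q\cdot\nabla(g^{-2})\\
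&=6\int_M\frac{\operatorname{div}(\mu V)}{g}-6\int_M\frac{\nabla\mu\cdot Q}{g^2}+6\int_M\frac{\mu\,\partial_tg}{g^2}.
\end{aligned}
$$

By Lemma 4.1, the first term is $O(1+E)$, and the second is bounded by $C\int_Mg^{-1/2}\gamma\lesssim\sigma(1+E)^{1/2}$. The third equals

$$
-6\frac{d}{dt}\int_M\frac{\mu}{g}+6\int_M\frac{\partial_t\mu}{g},
$$

and the last integral is $O(1+E)$. We conclude by summing over the pairs, since $\sigma\ge1$. ∎

**Lemma 5.4 (Inertia).** *For almost every $t$,*

$$
\Big|\int\rho u\cdot\varphi\Big|\lesssim1,\qquad\Big|\int\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)\Big|\lesssim E+\sigma^2 .
$$

*Proof.* The first bound holds because $\varphi$ is bounded in $L^2$.

For the second, $\varphi^c$ and the region outside the gaps contribute at most $C(\|u\|_{L^2(B)}+\|u\|_{L^4(B)}^2)\lesssim\sigma^2$. In a gap, $|u|\lesssim1+|v|$. By (5.1) and (4.2), its contribution is at most

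$$
C\int_G(1+|v|^2)\,g^{-3/2}\lesssim\int_Mg^{-1/2}dx+\|v/g\|^2_{L^2(G)}\lesssim E+\sigma^2 .\qquad∎
$$

### 5.3 Limit passage at the collision time

*Proof of Theorem 3.2, part 2.* By Lemma A.1, for almost all $t_0<s<t<T$,

$$
-\nu\int_s^t\!\!\int\nabla u:\nabla\varphi=\Big[\int\rho u\cdot\varphi\Big]_s^t-\int_s^t\!\!\int\Big(\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)+\rho f\cdot\varphi\Big).
$$

Fix such an $s$. Proposition 5.3 and Lemma 5.4 give

$$
E(t)\le E(s)+C+C\int_s^T\big(\sigma^2+\|f\|_{L^2(B)}\big)+C\int_s^tE .
$$

By Gronwall's inequality, $E$ is bounded on $[s,T)$. Fatou's lemma then gives $\int_M\mu(T)/g(T)\,dx<\infty$ for every pair in contact.

Near a contact point $c$, however, $\mu(T)$ is bounded below by a positive constant and $g(T,x)\lesssim|x-c|^2$. Since $M$ is two-dimensional, the integral diverges. This contradiction shows that the configuration at time $T$ is jammed. ∎

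## 6 Applications

We prove Corollary 3.3. In each case we suppose that there is a first contact at time $T$, and we contradict Theorem 3.2.

**Lemma 6.1.** *If every $C_{ij}$ is finite or convex, then $F(T)$ is connected.*

*Proof.* We add the bodies one at a time. Let $K=S_0\cup\dots\cup S_{i-1}$, and assume that its complement is connected. The set $K\cap S_i$ is a finite disjoint union of compact convex sets. By Alexander duality, $H_1(\mathbb R^3\setminus(K\cap S_i))=0$. The Mayer–Vietoris sequence of the connected open sets $\mathbb R^3\setminus K$ and $\mathbb R^3\setminus S_i$ shows that their intersection is connected. ∎

When $F(T)$ is connected, the pressure drops out of (3.1). Jamming then means that

$$
\sum_l\lambda_l\ell_{c_l}=0\quad\text{for a non-empty family with all }\lambda_l>0. \tag{6.1}
$$

### 6.1 Case 1: convex bodies

By Lemma 6.1, the fluid is connected. Choose an interior point $a_i$ of each $S_i(T)$. If $S_0\neq\emptyset$, take $a_0$ as the origin. Let $\xi_i$ be the constant field $a_i$, which corresponds to dilating the configuration of centres.

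At $c\in C_{ij}$, the common tangent plane separates the two bodies. Hence $\ell_c(\xi)=(a_i-a_j)\cdot n_j(c)>0$, which contradicts (6.1). ∎

### 6.2 Case 2: an arbitrary body above a plane

Let $\Omega=\{(x,z)\in\mathbb R^2\times\mathbb R:z>0\}$. The upward translation opens every contact, so (6.1) is impossible. It remains to show that $F(T)$ is connected, that is, that the body cannot seal off a pocket like an upturned cup.

We work in the frame of the body, which occupies $K=S_1(T)$. The wall is $\{z=-a(t,x)\}$, where $a$ is affine in $x$, has Lipschitz coefficients, and satisfies $a(T)=0$. For $t<T$ we have $a>0$ on $\mathcal C=K\cap\{z=0\}$. The relative velocity $v=(v_h,v_3)$ vanishes on $K$.

Only one component of $F(T)$ is unbounded. Suppose that $F_1$ is a bounded one, and let

$$
D=\{x\notin\mathcal C:(x,0)\in\partial F_1\}
$$

be its floor. This set is open and bounded, and $\partial D\subset\mathcal C$. It is non-empty because $\mathbb R^3\setminus K$ is connected.

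For $t<T$, the affine function $a$ is positive on $\partial D$, and hence on $D$. Put $Y(t)=\int_Da\,dx>0$. By equivalence of norms on affine functions, $\sup_Da\lesssim Y$.

Approximate $v$ in $H^1_{loc}$ by smooth fields vanishing near $K$. The divergence theorem in $F_1$ then gives $\int_Dv_3(x,0)\,dx=0$. With $Q=\int_{-a}^0v_h\,dz$, conservation of mass reads

$$
\partial_ta+\operatorname{div}Q+v_3(\cdot,0)=0\quad\text{in }D.
$$

At a fixed time, we test this equation with $\eta=\min\{1,\operatorname{dist}(\cdot,\partial D)/Y\}$ and obtain

$$
\dot Y=\int_D(1-\eta)\,\partial_ta+\int_D\nabla\eta\cdot Q+\int_D(1-\eta)\,v_3(\cdot,0).
$$

All the integrands are supported within distance $Y$ of $\mathcal C$. By part 1 of Theorem 3.2, this set has area $O(Y)$. Above each of its points, the body is met at height $O(Y^2)$. Integrating vertically from the body, we get $|v(x,z)|\lesssim Y^{1/2}\gamma(x)$ there for $-a\le z\le0$, with $\|\gamma\|_{L^2}\lesssim\sigma$.

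The three terms are therefore $O(Y)$, $O(Y\sigma)$ and $O(Y\sigma)$. Thus $|\dot Y|\lesssim\sigma Y$, which is incompatible with $Y(T)=0$. ∎

### 6.3 Case 3: generic shapes

Write $H_i=(h_i+P_i)\circ X_i^{-1}$. We show that, for almost every $P$, all contact sets are finite and (6.1) fails, in every placement of the bodies. By Lemma 6.1, this suffices. The exceptional sets below are projections of $\sigma$-compact sets, so they are measurable and Fubini's theorem applies.

*Finitely many contacts.* Fix $j<i$ and $P_j$. Let $\Sigma=\partial S_j^P$, or $\Sigma=\partial\Omega$ if $j=0$, and let $X_i$ be the displacement relative to this body. Seven distinct contact points $c_1,\dots,c_7\in\Sigma$ satisfy

$$
H_i(c_l)=0,\qquad\nabla_\Sigma H_i(c_l)=0 .
$$

These are $21$ equations for the $6+14=20$ unknowns $(X_i,c_1,\dots,c_7)$. Polynomials of degree $13$ can interpolate arbitrary values and gradients at seven distinct points. The equations are thus submersive in $P_i$. By parametric transversality, they have no solution for almost every $P_i$.

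*No balanced contact forces.* We view (6.1) as a critical point condition, as is done for hard spheres in [BBK]. Fix $P$ and replace every $P_i$ by $P_i-r$, with $r\in\mathbb R$. Suppose that some placement of the resulting bodies satisfies (6.1), with $c_l\in C_{i_lj_l}$. Consider the smooth function

$$
\mathcal L(X,c,\alpha)=\sum_l\ \sum_{i\in\{i_l,j_l\}\setminus\{0\}}\alpha_{l,i}\,H_i(c_l).
$$

Here $X$ ranges over all $N$-tuples of rigid displacements, and $\sum\alpha_{l,i}=1$. The point $c_l$ ranges over $\partial\Omega$ if $j_l=0$, and over $\mathbb R^3$ otherwise.

At the given placement, take $\alpha_{l,i}$ proportional to $\lambda_l/|\nabla H_i(c_l)|$. Then:

- the derivative in $\alpha$ vanishes, because all the $H_i(c_l)$ equal $r$;
- the derivative in $c_l$ vanishes, because the two normals at a contact are opposite;
- the derivative in $X$ along $\xi$ is proportional to $\sum\lambda_l\ell_{c_l}(\xi)=0$.

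So $r$ is a critical value of $\mathcal L$. There are countably many lists $(i_l,j_l)$, and by Sard's theorem such values of $r$ form a null set. Fubini's theorem concludes the proof. ∎

## Appendix A. Extension of the class of test fields

**Lemma A.1.** *Let the bodies be disjoint on a compact time interval $I$. Let $\varphi\in L^\infty(I;H^1)$ be divergence-free and supported in a fixed ball, with $\partial_t\varphi\in L^\infty(I;L^2)$. Suppose that $\varphi=\xi_i(t)$ on $S_i(t)$ for $0\le i\le N$, with $\xi$ Lipschitz. Then, for almost all $s<t$ in $I$,*

$$
\Big[\int\rho u\cdot\varphi\Big]_s^t=\int_s^t\!\!\int\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\nu\nabla u:\nabla\varphi+\rho f\cdot\varphi .
$$

*Proof.* Let $b=\sum_{i\ge1}\operatorname{curl}(\chi_iW_i)$. Here $W_i$ is a polynomial vector potential depending linearly on $\xi_i$, and $\chi_i$ is a cut-off moving with $S_i$, equal to $1$ near it and vanishing near the other bodies. The field $\psi=\varphi-b$ is divergence-free and vanishes on all the bodies.

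Let $Z$ be a sum of smooth fields with disjoint compact supports, one attached to each body and equal to $n_i$ on its boundary. For $i=0$, we multiply $n_0$ by a non-negative cut-off equal to $1$ on a large ball. Put $\Phi_\varepsilon=\mathrm{Id}+\varepsilon Z$ and

$$
\psi_\varepsilon=\Big(\frac{D\Phi_\varepsilon\,\psi}{\det D\Phi_\varepsilon}\Big)\circ\Phi_\varepsilon^{-1}.
$$

This Piola transform is divergence-free and vanishes in a neighbourhood of the bodies. As $\varepsilon\to0$, we have $\psi_\varepsilon\to\psi$ in $L^4(I;H^1)$ and $\partial_t\psi_\varepsilon\to\partial_t\psi$ in $L^2(I;L^2)$.

We mollify $b+\psi_\varepsilon$ in space and time, which preserves rigidity on smaller neighbourhoods. After multiplication by a cut-off in time, this gives admissible fields in (2.1). The energy class gives $\rho|u|^2\in L^{4/3}(I;L^2_{loc})$, so we can pass to the limit in every term. Finally, we let the time cut-off tend to the indicator function of $(s,t)$. ∎
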